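# The analytic Anosov–Katok principle on toric symplectic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Berger proved that Anosov–Katok constructions on the sphere, the disk and the cylinder can be made real-analytic. We prove such a principle on every compact toric symplectic manifold, in every dimension, with the conjugacies controlled in the $C^\infty$ topology of the whole manifold. In particular, $\mathbb{CP}^d$ carries an analytic Hamiltonian diffeomorphism with exactly $d+2$ ergodic measures. The method also gives an analytic Hamiltonian with two degrees of freedom that has a non-resonant, Lyapunov unstable elliptic equilibrium.

## 1. Introduction

The approximation by conjugation (AbC) method [AK] produces diffeomorphisms $f=\lim h_n^{-1}R_{\alpha_n}h_n$, where $R$ is a circle or torus action. In the analytic category, the difficulty is to keep these maps holomorphic on a fixed complex domain.

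### Previous results

* Analytic volume-preserving AbC constructions were known on odd spheres [FK] and on tori [BK]. For symplectic tori, see [BT] and [B2, §2].
* Berger [B2], building on [B1], proved the *AbC principle* on the sphere, the disk and the cylinder: a property realized by a smooth AbC scheme is realized by an analytic symplectomorphism. His schemes control the conjugacies only away from the poles and the boundary. He asked which other symplectic manifolds satisfy such a principle, and pointed to toric manifolds.
* Delaporte [D1, D2] obtained ergodic examples on these three surfaces, and then examples with exactly three ergodic measures. His AbC$^\star$ principle controls the conjugacies away from a pair of curves.
* Le Roux and Seyfaddini [LS] constructed $C^\infty$ Hamiltonian diffeomorphisms of toric manifolds whose only ergodic measures are the volume and the Dirac masses at the fixed points of the torus.
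* Fayad [Fa] constructed analytic Hamiltonians with unstable non-resonant elliptic equilibria in three or more degrees of freedom. See [FPSS] for density results in five or more. Berger's unstable elliptic fixed points correspond to periodic orbits in two degrees of freedom, not to equilibria.

### New results

Let $M$ be a compact connected toric symplectic manifold of dimension $2d$, with torus action $(R_\alpha)_{\alpha\in T}$ and its standard analytic structure (§5). Give $\mathrm{Symp}(M)$ the $C^\infty$ topology. Let $\mathrm{Ham}_\alpha(M)$ be the group of time-one maps of smooth, time-dependent, $R_\alpha$-invariant Hamiltonians.

An **AbC scheme** consists of $\alpha_0\in T$ and a rule, which may depend on all earlier choices. Start with $h_0=\mathrm{id}$. At stage $n\ge0$:

1. The rule supplies an open set $U_n\subset\mathrm{Symp}(M)$ meeting $\mathrm{Ham}_{\alpha_n}(M)\circ h_n$. One chooses $h_{n+1}\in U_n$ such that $h_{n+1}h_n^{-1}$ commutes with $R_{\alpha_n}$.
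2. The rule supplies a set $A_n\subset T$ with $\alpha_n\in\overline{A_n}$. One chooses $\alpha_{n+1}\in A_n$.

A sequence of such choices is a *realization* of the scheme. We write $f_n=h_n^{-1}R_{\alpha_n}h_n$.

**Theorem A.** *Every AbC scheme on $M$ has a realization in which all $h_n$ are real-analytic and $f_n$ converges in $C^\infty$ to a real-analytic Hamiltonian diffeomorphism $f$.*

The proof gives more: $f$ has a lift that is holomorphic on an arbitrarily large complex ball and is arbitrarily close there to a linear rotation. The case $M=S^2$ recovers Berger's theorem (Remark 3), and leaves no uncontrolled region on the sphere.

**Theorem B.** *There is a real-analytic Hamiltonian diffeomorphism of $M$ whose ergodic probability measures are exactly the normalized volume and the Dirac masses at the points of the finite fixed set $M^T$. These points are its only periodic points. They are Lyapunov unstable, and their eigenvalues have modulus one and are not roots of unity.*

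**Theorem C.** *There is a real-analytic Hamiltonian near $0\in\mathbb R^4$ for which $0$ is a Lyapunov unstable equilibrium with eigenvalues $\pm ia_1,\pm ia_2$, where $a_1,a_2$ are real and rationally independent. It can be chosen holomorphic on any given ball about $0$ in $\mathbb C^4$, and uniformly close there to any given form $b_1(q_1^2+p_1^2)+b_2(q_2^2+p_2^2)$ with $b_1b_2<0$.*

To my knowledge, Theorems A and B are the first results of their kind for $d\ge2$, and Theorem C is the first such example in two degrees of freedom. Non-toric manifolds are not treated, and the frequencies in Theorem C are not prescribed.

### Method and credit

All three theorems follow from an equivariant approximation result, Theorem D below. Without symmetry, such approximation is obtained by composing real shears [BT, DW], in the spirit of Andersén–Lempert theory [AL]. With rotational symmetry, the natural shears are not real.

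We therefore use a non-real automorphism on one half of a complex domain and its conjugate on the other half. A preliminary twist moves the interface into a region where the two nearly agree, so that they can be glued.

The use of Runge's theorem, of small deformations of the complex structure, and of non-injective conjugacies comes from [B1, B2]. The gluing is in the spirit of Forstnerič's construction of holomorphic submersions [Fo]. Section 6 follows the strategy of [LS] and uses Katok's idea of permuting small cubes [K].

## 2. The approximation theorem

Write points of $\mathbb V=\mathbb C^m\times\mathbb C^m$ as $Z=(z,w)$. Put
$$|Z|^2=\tfrac12(|z|^2+|w|^2),\qquad B_r=\{|Z|<r\},\qquad \mu_j=z_jw_j,$$
$$\omega=i\sum dz_j\wedge dw_j,\qquad \sigma(z,w)=(\bar w,\bar z).$$
Then $\sigma^*\omega=\bar\omega$. The fixed set $V=\{w=\bar z\}$ of $\sigma$ is the standard symplectic $\mathbb R^{2m}$, with $z_j=(q_j+ip_j)/\sqrt2$.

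A holomorphic function $F$ has Hamiltonian field
$$X_F=i\sum_j(F_{w_j}\partial_{z_j}-F_{z_j}\partial_{w_j})$$
and real-time flow $\varphi_F^t$. We call $F$ *real* if $F\circ\sigma=\bar F$. In that case its flow commutes with $\sigma$.

The time-one map of $\theta\cdot\mu$ is $R_\theta(z,w)=(e^{i\theta_j}z_j,e^{-i\theta_j}w_j)_j$. For real $\theta$, this defines an action of $\mathbb T^m=(\mathbb R/2\pi\mathbb Z)^m$ commuting with $\sigma$.

Let $G\subset\mathbb T^m$ be a closed subgroup. A holomorphic map $g$ from a $\sigma$- and $G$-invariant open set to $\mathbb V$ is **$G$-admissible** if

* $g^*\omega=\omega$;
* $g$ commutes with $\sigma$ and with $G$;
* $(\xi\cdot\mu)\circ g=\xi\cdot\mu$ for every $\xi\in\operatorname{Lie}G$.

Admissible maps are locally biholomorphic but need not be injective. On a connected domain containing $0$, the third condition follows from the first two. Indeed, the two functions have the same Hamiltonian field, and both vanish at $0$ because $g(0)$ is fixed by $G$.

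**Theorem D.** *Let $\gamma$ be the time-one map of a smooth, compactly supported, time-dependent, $G$-invariant Hamiltonian on $V$. For every $r$, there are $G$-admissible maps defined near $\overline B_r$ that converge to $\gamma$ in $C^\infty(\overline B_r\cap V)$.*

Call a smooth map $V\to V$ *$G$-approximable* if it satisfies this conclusion. This class is closed under $C^\infty_{\rm loc}$ limits. It is also closed under composition: first approximate the inner map by some $g$, and then approximate the outer map using a ball that contains $g(\overline B_r)$.

We use the Lie–Trotter formula (see [Fo, §4.8]). If $X=X_1+\dots+X_l$ and the $X_i$ have complete flows $\varphi_i^t$, then $(\varphi_1^{t/n}\circ\dots\circ\varphi_l^{t/n})^n$ converges to the time-$t$ map of $X$, with all derivatives, on compact subsets of the domain of that map.

## 3. Gluing an automorphism to its conjugate

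Let $\nu$ be a smooth, strictly plurisubharmonic function on $\mathbb V$ that is invariant under $\sigma$ and $G$. Assume that the sets $D_s=\{\nu<s\}$, $0<s\le1$, are bounded and star-shaped about $0$.

Let $\rho:\mathbb V\to\mathbb R$ be smooth and $G$-invariant, with $\rho\circ\sigma=-\rho$. Put
$$\Sigma=D_1\cap\{|\rho|<1\}.$$
This open set contains $D_1\cap V$.

**Lemma 1.** *Let $F_n$ be $G$-equivariant holomorphic symplectic automorphisms of $\mathbb V$. Suppose that they converge locally uniformly on $\Sigma$ to a map $F$ commuting with $\sigma$. Then for each $s\in(0,1)$ there are $G$-admissible maps $g_n:D_s\to\mathbb V$, for $n$ large, converging to $F$ locally uniformly on $D_s\cap\Sigma$.*

**Proof.** Fix $s<s_1<s_2<s_3<1$.

*Step 1: smooth gluing.* Choose a smooth $\beta:\mathbb R\to[0,1]$ with $\beta(t)+\beta(-t)=1$ and $\beta=1$ on $[\frac12,\infty)$. Set
$$\Phi_n=\beta(\rho)\,F_n+\beta(-\rho)\,\sigma F_n\sigma .$$
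This map commutes with $\sigma$ and $G$. On $\{|\rho|>\frac12\}$ it is holomorphic and symplectic. On $\Sigma$ it converges in $C^\infty_{\rm loc}$ to $F$, which is also holomorphic and symplectic.

Hence, for large $n$, $\Phi_n$ is a local diffeomorphism near $\overline D_{s_3}$. Writing $J$ for the standard complex structure, we have
$$J_n:=\Phi_n^*J\to J,\qquad \omega_n:=\Phi_n^*\omega\to\omega\qquad\text{in }C^\infty(\overline D_{s_3}).$$
The structure $J_n$ is integrable, and $\omega_n^m$ is a nowhere vanishing $J_n$-holomorphic form of top degree.

*Step 2: restoring holomorphy.* We use Hörmander's estimate in the following form [Dm, Ch. VIII, Thm. 6.1]. Let $\nu$ be smooth and strictly plurisubharmonic on a Stein manifold of dimension $N$, and use the Kähler metric $i\partial\bar\partial\nu$. Then every $\bar\partial$-closed $(N,1)$-form $\eta$ with $\int|\eta|^2e^{-\nu}<\infty$ equals $\bar\partial v$ for some $v$ with
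$$\int|v|^2e^{-\nu}\le\int|\eta|^2e^{-\nu}.$$

For large $n$, the function $\nu$ is strictly $J_n$-plurisubharmonic on $\overline D_{s_3}$. So $(D_{s_3},J_n)$ is Stein, with exhaustion $-\log(s_3-\nu)$, and the associated metrics converge on $\overline D_{s_3}$.

Let $\zeta$ be a coordinate function of $\mathbb V$. Apply the estimate to $\bar\partial_{J_n}(\zeta\omega_n^m)$, which tends to $0$. Dividing the solution by $\omega_n^m$ gives functions $v_n$ with
$$\bar\partial_{J_n}v_n=\bar\partial_{J_n}\zeta,\qquad \|v_n\|_{L^2}\to0 .$$
The operators $\bar\partial_{J_n}$ on functions are overdetermined elliptic and their coefficients converge in $C^\infty$. Also $\bar\partial_{J_n}\zeta\to0$ in $C^\infty$. Interior estimates therefore give $v_n\to0$ in $C^\infty_{\rm loc}$.

The functions $\zeta-v_n$ are the components of $J_n$-holomorphic maps $\phi_n:D_{s_3}\to\mathbb V$ tending to the identity. The group $G$ preserves $J_n$, and $\sigma$ reverses it. We may thus replace $\phi_n$ by $\int_G R_{-\theta}\phi_nR_\theta\,d\theta$, and then by $\frac12(\phi_n+\sigma\phi_n\sigma)$. Now $\phi_n$ also commutes with $G$ and $\sigma$.

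For large $n$, $\phi_n$ embeds $D_{s_2}$ onto a set containing $\overline D_{s_1}$. The map $Q_n=\Phi_n\circ\phi_n^{-1}$ is holomorphic on $D_{s_1}$ and commutes with $G$ and $\sigma$. Moreover $Q_n^*\omega\to\omega$, and $Q_n\to F$ locally uniformly on $\Sigma\cap D_{s_1}$.

*Step 3: restoring the symplectic form.* The radial homotopy formula gives $Q_n^*\omega-\omega=d\eta_n$. Here $\eta_n$ is a $G$-invariant holomorphic $1$-form with $\sigma^*\eta_n=\bar\eta_n$, and $\eta_n\to0$. Following Moser, define $Y_t$ by
$$\iota_{Y_t}(\omega+t\,d\eta_n)=-\eta_n .$$
For large $n$, the time-one map $\chi_n:D_s\to D_{s_1}$ of $Y_t$ exists. It is holomorphic, commutes with $G$ and $\sigma$, tends to the identity, and satisfies $\chi_n^*Q_n^*\omega=\omega$. Take $g_n=Q_n\circ\chi_n$. ∎

## 4. Proof of Theorem D

Fix $k\in\mathbb Z^m\setminus\{0\}$ and let $G_k=\{\theta\in\mathbb T^m:e^{ik\cdot\theta}=1\}$. Define
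$$x=\prod_{k_j>0}z_j^{k_j}\prod_{k_j<0}w_j^{-k_j},\qquad y=\prod_{k_j>0}w_j^{k_j}\prod_{k_j<0}z_j^{-k_j},$$
$$u=\frac{k\cdot\mu}{|k|^2},\qquad c=\mu-uk .$$
These functions are $G_k$-invariant, and $x\circ\sigma=\bar y$. Since $\operatorname{Lie}G_k=k^\perp$, the vector $c$ is preserved by $G_k$-admissible maps and by flows of $G_k$-invariant Hamiltonians. We have
$$xy=P(c,u):=\prod_j(c_j+k_ju)^{|k_j|}\tag{1}$$
and
$$X_ux=-X_xu=ix,\qquad X_uy=-X_yu=-iy,\qquad X_yx=-X_xy=i\,\partial_uP.\tag{2}$$

For a polynomial $\psi$ in one variable, define the *twist*
$$\Theta_\psi(Z)=R_{\psi(u)k/|k|^2}(Z).$$
It is the time-one map of $\Psi(u)$, where $\Psi'=\psi$. So it is a $\mathbb T^m$-equivariant symplectic automorphism of $\mathbb V$ that preserves $\mu$. It satisfies
$$x\circ\Theta_\psi=e^{i\psi(u)}x,\qquad y\circ\Theta_\psi=e^{-i\psi(u)}y,\tag{3}$$
and it commutes with $\sigma$ if $\psi$ has real coefficients.

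**Proposition 2.** *The real Hamiltonian $H_k=e^{-u^2}(x+y)$ has a complete flow on $V$, and each map of this flow is $G_k$-approximable.*

**Proof.** Write $H=H_k$.

*Step 1: splitting into complete Hamiltonians.* The variables occurring in $x$ Poisson commute. The flow of $x$ therefore fixes them and moves the other variables linearly in time, so it is complete on $\mathbb V$. The same holds for $y$. By (3),
$$H_+:=e^{-u^2}x=x\circ\Theta_{iu^2},\qquad H_-:=e^{-u^2}y=y\circ\Theta_{-iu^2}.$$
Hence $H_\pm$ also have complete flows. The maps
$$\Pi_n^t=(\varphi_{H_+}^{t/n}\circ\varphi_{H_-}^{t/n})^n$$
are $G_k$-equivariant symplectic automorphisms of $\mathbb V$. They converge locally uniformly to $\varphi_H^t$ wherever the latter is defined.

*Step 2: a uniform existence time.* Fix $C>0$. Put $\rho_0=|x|^2-|y|^2$ and
$$W_a=\{|c|<C,\ |\operatorname{Im}u|<C+a,\ |\rho_0|<a\},\qquad a=1,2.$$
We claim that there is $\tau=\tau(C)>0$ such that $\varphi_H^t$ is defined on all of the unbounded set $W_1$ for $|t|\le\tau$.

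We have
$$X_H=e^{-u^2}\big(X_x+X_y-2u(x+y)X_u\big).\tag{4}$$
By (2), each of $\dot u,\dot x,\dot y$ is $e^{-u^2}$ times a polynomial in $c,u,x,y$. On $W_2$,
$$|x|^2,\ |y|^2\le|P(c,u)|+2,\qquad |e^{-u^2}|\le e^{2(C+2)^2-|u|^2}.$$
Thus $\dot u$ and $\dot\rho_0$ are bounded on $W_2$. So there is $\tau>0$ such that a solution starting in $W_1$ stays in $W_2$ for $|t|\le\tau$, as long as it exists. Along such a solution, $\mu$, $x$ and $y$ are bounded.

It remains to bound each coordinate $\zeta\in\{z_j,w_j\}$ along the solution. If $k_j=0$, then $\zeta$ is constant. Otherwise $\zeta$ occurs in exactly one of $x,y$, say in $x$. Put $\zeta'=X_y\zeta$, which is a constant times a monomial in the variables of $y$. Then:

* $X_x\zeta=0$ and $X_y\zeta'=0$;
* $X_u\zeta\in\mathbb C\zeta$ and $X_u\zeta'\in\mathbb C\zeta'$;
* $X_x\zeta'$ is a polynomial with the same $\mathbb T^m$-weight as $\zeta$, so it lies in $\zeta\,\mathbb C[\mu]$.

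By (4), the pair $(\zeta,\zeta')$ solves a linear system whose coefficients are entire functions of $\mu,x,y$. These coefficients are bounded along the solution, so there is no blow-up. This proves the claim.

The set $V\cap\{|c|<C\}$ is invariant and contained in $W_1$. Since $C$ is arbitrary, the flow on $V$ is complete.

*Step 3: short times.* Let $|t|\le\tau(C)$, and let $L\subset\{|c|<C\}$ be any compact set. We show that $\varphi_H^t$ is a $C^\infty$ limit, near $L\cap V$ in $V$, of $G_k$-admissible maps defined near $L$.

Take
$$\nu=|Z|^2/r_0^2+|c|^2/C^2,$$
with $r_0$ so large that $L\subset D_s$ for some $s<1$. This function satisfies the assumptions of §3, and $|c|<C$ on $D_1$. Let $b\ge1$ bound $|u|,|x|,|y|$ on $D_1$.

On $D_1\cap\{|\operatorname{Im}u|\ge C+1\}$, formula (1) gives $|xy|\ge1$. On that set we therefore have
$$b^{-1}\le|x|,\ |y|\le b.\tag{5}$$
Choose $\kappa>0$ with $e^{2\kappa}b^{-2}-e^{-2\kappa}b^2\ge1$.

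Let $0<\delta<1$. By Runge's theorem there is a polynomial $\psi$ which, on the disk $|u|\le b$, is within $\delta$ of
$$0\ \text{ where }|\operatorname{Im}u|\le\tfrac12,\qquad \pm i(\kappa+1)\ \text{ where }\pm\operatorname{Im}u\ge1 .$$
Replacing $\psi(u)$ by $\frac12(\psi(u)+\overline{\psi(\bar u)})$, we may assume that its coefficients are real. Put
$$\rho=\rho_0\circ\Theta_\psi=e^{-2\operatorname{Im}\psi(u)}|x|^2-e^{2\operatorname{Im}\psi(u)}|y|^2 .$$
This function is $G_k$-invariant and odd under $\sigma$. By (5), $|\rho|\ge1$ on $D_1\cap\{|\operatorname{Im}u|\ge C+1\}$. Since $\Theta_\psi$ preserves $c$ and $u$, the set $\Sigma=D_1\cap\{|\rho|<1\}$ satisfies
$$\Theta_\psi(\Sigma)\subset W_1 .$$

By Steps 1 and 2, the automorphisms $\Pi_n^t\circ\Theta_\psi$ converge locally uniformly on $\Sigma$ to $\varphi_H^t\circ\Theta_\psi$, which commutes with $\sigma$. Lemma 1 gives $G_k$-admissible maps on $D_s$ that converge to this map in $C^\infty_{\rm loc}(D_s\cap V)$.

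As $\delta\to0$, the twist $\Theta_\psi$ tends to the identity uniformly on $D_1\cap\{|\operatorname{Im}u|<\frac12\}$, and hence in $C^\infty_{\rm loc}(D_1\cap V)$. This proves the assertion.

*Step 4: arbitrary times.* Given $r$ and $t$, choose $C>\max_{\overline B_r}|c|$ and an integer $l$ with $|t|/l\le\tau(C)$. Put $L_0=\overline B_r$.

For $i=1,\dots,l$ in turn, use Step 3 to choose an admissible approximation $g_i$ of $\varphi_H^{t/l}$ near $L_{i-1}$, and put $L_i=g_i(L_{i-1})$. The sets $L_i$ may be very large. However, they remain compact subsets of $\{|c|<C\}$, because $g_i$ preserves $c$ exactly. So the same $\tau(C)$ applies at every step.

Each $g_i$ can be chosen so that $\varphi_H^{t(l-i)/l}\circ g_i\circ\dots\circ g_1$ is as close as we wish, in $C^\infty(\overline B_r\cap V)$, to the corresponding map for $i-1$. Thus $g_l\circ\dots\circ g_1$ approximates $\varphi_H^t$. ∎

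**Proof of Theorem D.** Let $\mathcal F$ consist of the real polynomials $\Psi(\mu)$, together with the functions $H_k\circ\varphi^1_{\Psi(\mu)}$ for all $k\ne0$ with $G\subset G_k$. The flows of the $\Psi(\mu)$ consist of $G$-admissible automorphisms of $\mathbb V$. By Proposition 2, every element of $\mathcal F$ therefore has a complete, $G$-approximable flow on $V$.

We claim that the real span of $\mathcal F$ is dense in the space $C^\infty(V)^G$ of invariant functions. Given $\xi\in\mathbb R^m$ and $\vartheta\in\mathbb R$, choose $\Psi$ with $k\cdot\nabla\Psi=\xi\cdot\mu+\vartheta$. On $V$,
$$H_k\circ\varphi^1_{\Psi(\mu)}=2e^{-u^2}\operatorname{Re}\big(e^{i(\xi\cdot\mu+\vartheta)}x\big).$$
Differentiating in $\xi$ at $0$ shows that the closed span contains $e^{-u^2}\operatorname{Re}(a(\mu)x)$ for every complex polynomial $a$. Multiplying $a$ by the Taylor polynomials of $e^{u^2}$ shows that it contains $\operatorname{Re}(a(\mu)x)$.

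By decomposition into weights, every real $G$-invariant polynomial on $V$ is a sum of such terms and a polynomial in $\mu$. Invariant polynomials are dense in $C^\infty(V)^G$, by the Weierstrass theorem and averaging. This proves the claim.

Now $\gamma$ is a $C^\infty$ limit of compositions of flows of autonomous, compactly supported, $G$-invariant Hamiltonians. On any compact set, each such flow is a $C^\infty$ limit of flows of elements of the span of $\mathcal F$, by the claim and continuous dependence. By the Lie–Trotter formula, these are in turn limits of compositions of flows of elements of $\mathcal F$. Hence $\gamma$ is $G$-approximable. ∎

## 5. Proof of Theorem A

By Delzant's theorem [Dz], $M$ is equivariantly symplectomorphic to a reduction $N/K$, with $T=\mathbb T^m/K$. Here $K\subset\mathbb T^m$ is a subtorus acting freely on a compact level set
$$N=\{Z\in V:\ \xi\cdot\mu(Z)=\xi\cdot\mu^0\ \text{ for all }\xi\in\operatorname{Lie}K\}.$$
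This presentation defines the standard analytic structure on $M$.

A $K$-admissible map $g$ defined near $N$ preserves $N$ and induces an analytic symplectic map $[g]:M\to M$. This map is a covering that preserves the volume form, so it is a diffeomorphism.

Fix $\varepsilon>0$ and any $r$ with $N\subset B_r$. We construct lifts $\hat\alpha_n\in\mathbb T^m$ of $\alpha_n$, and $K$-admissible maps $\hat h_n$ near $\overline B_{r+1}$ and $\hat f_n$ near $\overline B_r$, such that $h_n=[\hat h_n]$ and
$$\hat f_n(\overline B_r)\subset B_{r+1},\qquad \hat h_n\circ\hat f_n=R_{\hat\alpha_n}\circ\hat h_n\ \text{ on }\overline B_r.\tag{6}$$
These conditions imply $[\hat f_n]=f_n$. Start with $\hat h_0=\mathrm{id}$ and $\hat f_0=R_{\hat\alpha_0}$.

*Choice of the conjugacy.* Take $\gamma\in\mathrm{Ham}_{\alpha_n}(M)$ with $\gamma h_n\in U_n$. Let $G$ be the closed subgroup generated by $K$ and $\hat\alpha_n$. Pull an invariant Hamiltonian of $\gamma$ back to $N$, extend it to $V$ with compact support, and average over $G$. The resulting time-one map preserves $N$ and induces $\gamma$.

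By Theorem D there is a $G$-admissible map $g$, defined on a ball containing $\hat h_n(\overline B_{r+1})$, with $[g]h_n\in U_n$. Put $\hat h_{n+1}=g\circ\hat h_n$. Since $g$ commutes with $R_{\hat\alpha_n}$, the choice $h_{n+1}=[g]h_n$ is allowed by the scheme, and
$$\hat h_{n+1}\circ\hat f_n=R_{\hat\alpha_n}\circ\hat h_{n+1}.$$

*Choice of the rotation.* For $\delta\in\mathbb R^m$, let $\Lambda_\delta$ be the time-one map of the real, $K$-invariant Hamiltonian $(\delta\cdot\mu)\circ\hat h_{n+1}$ on $B_{r+1}$. For small $\delta$ it is defined near the compact set $\hat f_n(\overline B_r)$. It is $K$-admissible and tends to the identity as $\delta\to0$. Since $\hat h_{n+1}$ is symplectic,
$$\hat h_{n+1}\circ\Lambda_\delta=R_\delta\circ\hat h_{n+1}.$$
Thus $\hat f_{n+1}=\Lambda_\delta\circ\hat f_n$ and $\hat\alpha_{n+1}=\hat\alpha_n+\delta$ satisfy (6). Because $\alpha_n\in\overline{A_n}$, we can choose $\delta$ so that
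$$\alpha_{n+1}\in A_n,\qquad |\delta|<2^{-n},\qquad \sup_{B_r}|\hat f_{n+1}-\hat f_n|<2^{-n-1}\varepsilon .$$

*The limit.* The maps $\hat f_n$ converge uniformly on $B_r$ to a $K$-admissible map $\hat f$ within $\varepsilon$ of $R_{\hat\alpha_0}$. Hence $f_n$ converges in $C^\infty$ to the analytic symplectomorphism $f=[\hat f]$. Each $f_n$ is Hamiltonian, and $ff_n^{-1}$ is $C^1$-close to the identity for large $n$. Since $H^1(M;\mathbb R)=0$, the map $f$ is Hamiltonian. ∎

**Remark 3 (Berger's three surfaces).** As in [B2], one reduces to $C^\infty$ schemes whose successive corrections are equivariant Hamiltonian maps supported in the open annulus. The first conjugacy is removed by conjugating the whole construction. Now apply Theorem A to $S^2$, choosing all remaining rotation numbers with even denominator at least $4$.

Then $h_n$ and $f$ fix the poles and commute with the half-turn. In a Darboux coordinate $z=\sqrt I\,e^{i\theta}$ at a pole, such a map is odd. It therefore equals $\sqrt I\,a(I,\theta)$, with $a$ analytic and nonvanishing. In the coordinates $(I,\theta)$ it is $(I|a|^2,\arg a)$, which is analytic up to $I=0$. So these maps also define analytic symplectomorphisms of the closed disk and the closed cylinder.

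## 6. Proof of Theorem B

We need a version of [LS, Prop. 4] in which the conjugacy is generated by an invariant Hamiltonian, and we give a complete proof. Write $\mathrm{vol}_O$ for the normalized volume on a set $O$.

**Lemma 4.** *Let $O\subset\mathbb R^{2d}$ be bounded, open and connected. Let $\mathcal L$ be a uniformly tight family of measures of mass at most one on $O$. Suppose that their marginals on the coordinate axes have densities forming a relatively compact subset of $L^1(\mathbb R)$. Then there are Hamiltonian diffeomorphisms $\gamma_n$, generated by Hamiltonians compactly supported in $O$, such that*
$$\sup_{\lambda\in\mathcal L}\Big|\int\phi\circ\gamma_n\,d\lambda-\lambda(O)\int\phi\,d\mathrm{vol}_O\Big|\to0$$
*for every $\phi\in C(\overline O)$.*

**Proof.** Fix $\varepsilon\in(0,1)$. Choose closed cubes $K_1,\dots,K_l\subset O$ from one grid, of diameter less than $\varepsilon$ and connected through common faces. We require that their union miss mass less than $\varepsilon$ for $\mathrm{vol}_O$ and for every $\lambda\in\mathcal L$. The cubes of a fine grid that meet a large connected compact subset of $O$ will do.

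Subdivide each $K_i$ into $(nl)^{2d}$ equal *cells*. The *core* of a cell is the concentric closed cube scaled by $1-\varepsilon$.

The cores of two adjacent cells can be exchanged by a Hamiltonian supported in the interior of the union of those cells. To see this, project to the symplectic coordinate plane in which the cells differ. We obtain two squares inside a rectangle. Take an even, positive, $2$-homogeneous function about the centre of the rectangle, smooth off the centre, with a sublevel set that contains the squares and lies inside the rectangle. Its flow is periodic, and the half-period map is the point reflection, which exchanges the squares. Make this function constant near the centre and outside that sublevel set, without changing its flow on the orbits through the squares, and subtract the outer constant. Finally, multiply by a cutoff in the remaining variables that equals one near the cores.

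Consequently every permutation of the cores can be realized. Colour each cell by its first grid index modulo $l$. Each colour occurs $(nl)^{2d}$ times, so we may choose $\gamma$ sending the cores of colour $i$ onto the cores in $K_i$.

For a bounded periodic function $e$ with mean $\bar e$, we have $\int e(nt)\varrho(t)\,dt\to\bar e\int\varrho$, uniformly for $\varrho$ in a compact subset of $L^1$. Apply this to the slabs of each colour and to the slabs between the cores. Uniformly in $\lambda\in\mathcal L$, we get
$$\sum_{i=1}^l\Big|\lambda(\text{cores of colour }i)-\frac{\lambda(O)}l\Big|\le(2d+1)\varepsilon+o(1)\qquad(n\to\infty).$$
The $K_i$ have equal volume and diameter less than $\varepsilon$. The lemma follows by taking $n$ large for each $\varepsilon$ and letting $\varepsilon\to0$. ∎

The $T$-action has finitely many stabilizers. We can therefore choose a circle $S\cong\mathbb R/\mathbb Z$ in $T$ whose fixed set is $M^T$. For all sufficiently large primes $q$, the subgroup of order $q$ in $S$ acts freely on $M\setminus M^T$. Let $\mathcal Q\subset S$ be the dense set of elements having such prime orders.

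Let $\lambda_p$ be the invariant probability measure on the $S$-orbit of $p$. It depends continuously on $p\in M$. Let $\Delta$ be the convex hull of $\mathrm{vol}_M$ and the Dirac masses at the points of $M^T$.

**Lemma 5.** *For every $\alpha\in\mathcal Q$ and every weak neighbourhood $\mathcal U$ of $\Delta$, there is $\gamma\in\mathrm{Ham}_\alpha(M)$ with $\gamma_*\lambda_p\in\mathcal U$ for all $p\in M$.*

**Proof.** All the measures involved are $R_\alpha$-invariant, so we work on $Y=M/\langle R_\alpha\rangle$. The set $Y^*=Y\setminus M^T$ is a symplectic manifold. Compactly supported Hamiltonians on $Y^*$ lift to invariant Hamiltonians on $M$. We measure distances between measures in the norm dual to bounded Lipschitz functions. Fix $\varepsilon>0$.

*A large chart.* Let $B\subset Y$ be the open neighbourhood of $M^T$ lying over small corners of the moment polytope. In action-angle coordinates, let $O$ be the product of the open truncated polytope with an open fundamental parallelepiped of $T/\langle\alpha\rangle$.

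Then $O$ is a bounded connected Darboux chart, disjoint from $B$, whose parametrization extends continuously to its closure. The set $Y\setminus(O\cup B)$ has zero volume. Take the corners so small that every probability measure of the form
$$a\,\mathrm{vol}_O+(\text{a positive measure on }B),\qquad a\ge0,\tag{7}$$
is within $\varepsilon$ of $\Delta$.

*Small flow boxes.* The generator of $S$ is a nonvanishing Hamiltonian field on $Y^*$. By the symplectic flow-box theorem and a linear change of coordinates, it equals $(1,\dots,1)$ in suitable Darboux coordinates near any point.

Cover $Y\setminus B$ by finitely many open cubes $Q_i$ whose closures lie in such charts. In these charts, every hyperplane on which one coordinate is constant is null for every $\lambda_p$.

Let $Z_\delta$ be the closed $\delta$-neighbourhood of $\bigcup\partial Q_i$. The functions $p\mapsto\lambda_p(Z_\delta)$ are upper semicontinuous and decrease to $0$ as $\delta\to0$. By Dini's theorem, we can fix $\delta$ with $\lambda_p(Z_\delta)<\varepsilon$ for all $p$.

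In each $Q_i\setminus\bigcup_{j<i}\overline Q_j$, take the open cubes of a fine grid that are contained in this set. This gives finitely many disjoint cubes $C_1,\dots,C_J$. They cover $Y\setminus(B\cup Z_\delta)$ up to grid hyperplanes, so
$$\lambda_p\Big(Y\setminus\big(B\cup\textstyle\bigcup_j C_j\big)\Big)<\varepsilon\qquad\text{for all }p.\tag{8}$$

An orbit visits $C_j$ a bounded number of times per period, since between visits it must leave a slightly larger cube. The marginal densities of $\lambda_p|_{C_j}$ are therefore sums of boundedly many indicator functions of intervals. So the family $\{\lambda_p|_{C_j}\}_p$ satisfies the hypotheses of Lemma 4 on $C_j$.

*Two applications of Lemma 4.* First apply it on $O$ to the finitely many absolutely continuous measures $\mathrm{vol}_{C_j}|_O$. We obtain $\gamma_2$, supported in $O$, such that each $(\gamma_2)_*\mathrm{vol}_{C_j}$ is within $\varepsilon$ of a measure of the form (7).

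Then apply it on each $C_j$. We obtain $\gamma_1$, supported in $\bigcup C_j$, such that for every $p$ the measure $(\gamma_2\gamma_1)_*\lambda_p$ is within $\varepsilon$ of
$$\sum_j\lambda_p(C_j)\,(\gamma_2)_*\mathrm{vol}_{C_j}+(\gamma_2)_*\big(\lambda_p|_{Y\setminus\bigcup C_j}\big).$$
The map $\gamma_2$ is the identity on $B$. By (7) and (8), the displayed measure is within $4\varepsilon$ of $\Delta$. Take $\gamma=\gamma_2\gamma_1$, with $\varepsilon$ small. ∎

**Proof of Theorem B.** Let $\Delta_j$ be the open $1/j$-neighbourhood of $\Delta$, which is convex. Let $\mathcal O_j$ be the set of symplectomorphisms all of whose invariant probability measures lie in $\Delta_j$. It is open, because a limit of invariant measures of converging maps is invariant under the limit map.

We define a scheme with all $\alpha_n\in\mathcal Q$. Along the way we choose open neighbourhoods $\mathcal N_j$ of $f_j$, for $j\ge1$, with $\overline{\mathcal N_j}\subset\mathcal O_j$.

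At stage $n$, put
$$U_n=\{h:\ (h^{-1})_*\lambda_p\in\Delta_{n+1}\text{ for all }p\}.$$
This set is open, by compactness of $M$. The map $h_n$ is a product of maps commuting with rotations whose fixed set is $M^T$. So it permutes $M^T$ and preserves $\Delta$. Lemma 5 therefore gives $\gamma\in\mathrm{Ham}_{\alpha_n}(M)$ with $\gamma^{-1}h_n\in U_n$, as required.

Given $h_{n+1}\in U_n$, let $A_n$ be the set of $\alpha\in\mathcal Q\setminus\{\alpha_n\}$ such that
$$h_{n+1}^{-1}R_\alpha h_{n+1}\in\mathcal O_{n+1}\cap\mathcal N_1\cap\dots\cap\mathcal N_n .$$
Every $\alpha\in\mathcal Q\setminus\{\alpha_n\}$ close enough to $\alpha_n$ qualifies. Indeed, the displayed map is then close to $f_n$. Also $\alpha$ has large order, so the ergodic measures of $R_\alpha$ are uniformly close to measures $\lambda_p$. We further restrict $A_n$ to so small a neighbourhood of $\alpha_n$ that $\alpha_\infty=\lim\alpha_n$ is a Liouville number.

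Theorem A gives an analytic limit
$$f\in\bigcap_j\overline{\mathcal N_j}\subset\bigcap_j\mathcal O_j .$$
It preserves volume and fixes $M^T$ pointwise. Its invariant probability measures therefore form exactly the simplex $\Delta$, and its ergodic measures are the vertices of $\Delta$.

Any further periodic orbit would carry a further ergodic measure, so there is none. Ergodicity of the volume makes almost every forward orbit dense, so the fixed points are unstable. Their eigenvalues are limits of eigenvalues of $R_{\alpha_n}$ at points of $M^T$. They thus have the form $e^{2\pi i l\alpha_\infty}$ with $l\in\mathbb Z\setminus\{0\}$, and are not roots of unity. ∎

## 7. Proof of Theorem C

Take $m=2$ and $r\ge2$, and put $\mathbb D=\overline B_1\cap V$. Let $\mathcal H$ be the Banach space of bounded real holomorphic functions on $B_r$.

Say that $E\in\mathcal H$ has property $(P_n)$ if it has a forward orbit segment in $B_r\cap V$ going from $\{|Z|<1/n\}$ to $\{|Z|>\frac12\}$. This is an open condition in $\mathcal H$.

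We construct inductively:

* vectors $a^n\in\mathbb R^2$ whose entries have a negative rational ratio;
* holomorphic symplectic maps $\hat h_n$ near $\overline B_r$, commuting with $\sigma$ and fixing $0$;
* smooth maps $j_n$ from a neighbourhood of $\mathbb D$ in $V$ to $B_r\cap V$, with $\hat h_n\circ j_n=\mathrm{id}$, $j_n(0)=0$, and $|j_n|>\frac12$ on $\partial\mathbb D$.

Put $E_n=(a^n\cdot\mu)\circ\hat h_n$. Start with $\hat h_0=j_0=\mathrm{id}$, and choose $a^0$ so that $E_0$ is close to the given quadratic form.

*Stretching a torus.* Choose $k\in\mathbb Z^2$ with positive entries and $k\cdot a^n=0$, and use the notation of §4. On $V$, put $s=\mu_1+\mu_2=|Z|^2$ and
$$F=\chi(s)\operatorname{Re}x ,$$
where $\chi$ is smooth, positive for $s<1$, and zero for $s\ge1$. This Hamiltonian is $G_k$-invariant. Its flow preserves $c$ and $F$, fixes $0$, fixes $\{s\ge1\}$ pointwise, and satisfies
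$$\dot s=(k_1+k_2)\,\chi(s)\operatorname{Im}x .$$

On the invariant set $\{c=0,\ F=0,\ 0<s<1\}$ we have $x=\pm i|x|$, and $|x|$ is a positive continuous function of $s$. Along these orbits, $s$ therefore tends to $1$ or to $0$, according to the sign.

The torus $\mathcal T=\{c=0,\ s=\frac12\}\subset V$ is a $\mathbb T^2$-orbit and contains points of both signs. So for large $t$, the set $j_n\varphi_F^t(\mathcal T)$ meets both
$$\{|Z|<1/(n+1)\}\quad\text{and}\quad\{|Z|>\tfrac12\}.\tag{9}$$

*The next conjugacy.* By Theorem D, choose a $G_k$-admissible approximation $g$ of $\varphi_F^{-t}$ on a ball containing $\overline B_2\cup\hat h_n(\overline B_r)$. It fixes $0$, which is the only fixed point of $G_k$.

If the approximation is close enough, $g|_{B_2\cap V}$ is an embedding whose inverse is defined near $\mathbb D$ and is close there to $\varphi_F^t$. Then
$$\hat h_{n+1}=g\circ\hat h_n,\qquad j_{n+1}=j_n\circ(g|_{B_2\cap V})^{-1}$$
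satisfy the inductive conditions, and $j_{n+1}(\mathcal T)$ meets both sets in (9). Since $a^n\in\operatorname{Lie}G_k$, we also have
$$(a^n\cdot\mu)\circ\hat h_{n+1}=E_n .$$

*The next frequency.* If $a$ has rationally independent entries, the flow of $(a\cdot\mu)\circ\hat h_{n+1}$ is minimal on $j_{n+1}(\mathcal T)$. This Hamiltonian therefore has property $(P_{n+1})$.

Take such an $a$ close to $a^n$, and then take $a^{n+1}$ with rational ratio close to $a$. Then $E_{n+1}$ has property $(P_{n+1})$, and $(E_{n+1},a^{n+1})$ is as close as we wish to $(E_n,a^n)$. We can also ensure that the ratio of the entries of $a^{n+1}$ differs from the $(n+1)$-st rational number in a fixed enumeration.

*The limit.* During the induction we can thus choose closed balls in $\mathcal H\times\mathbb R^2$ centred at $(E_n,a^n)$, each inside the interior of the preceding one, with radii tending to zero. The first radius is as small as we wish. For $n\ge1$, we require that throughout the $n$-th ball property $(P_n)$ holds and the frequency ratio differs from the $n$-th rational number.

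Let $(E,a)$ be the common point of these balls. Then $a_1/a_2$ is irrational, and $E$ has property $(P_n)$ for every $n$. Each $X_{E_n}$ vanishes at $0$, and its linearization there is conjugate to that of $X_{a^n\cdot\mu}$. Hence $0$ is an equilibrium of $E$ with eigenvalues $\pm ia_1,\pm ia_2$. The properties $(P_n)$ show that it is Lyapunov unstable. ∎
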